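\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Wr}{Wr}

\title{\bf Maximal Baxter equations and the spectrum\\ of the restricted solid-on-solid models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a root of unity, Baxter's difference equation has a full set of solutions with a common multiplier only for exceptional coefficients. We prove that these coefficients are exactly the eigenvalues of the restricted solid-on-solid models of Andrews--Baxter--Forrester and Jimbo--Miwa--Okado, and that each has a single eigenvector. The functional Bethe ansatz of Bazhanov and Reshetikhin for these models is therefore complete and has no spurious solutions. This holds for every rank, level, elliptic nome and length, and includes the homogeneous chain, whose joint spectrum is simple for real nome. The trigonometric case answers a question of Korff on the meaning of the second solution of the six-vertex $TQ$-equation at odd roots of unity. It also yields a version of the Shapiro conjecture for rational curves of any degree in a Grassmannian.
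\end{abstract}

\section{Introduction}

Baxter's method \cite{Bx72} replaces the diagonalization of a transfer matrix by a linear difference equation. For the models attached to $sl_n$ this equation has order $n$,
\begin{equation}
\sum_{k=0}^{n}(-1)^k\,T_k(u)\,Q(u-k)=0,\qquad T_0(u)=\phi(u),\quad T_n(u)=\phi(u+1). \label{TQ}
\end{equation}
The spectral variable $u$ is measured in units of the crossing parameter, $\phi$ is a known product over the $M$ sites of the chain, and $T_1,\dots,T_{n-1}$ are the unknown eigenvalues. The case $n=2$ is the $TQ$-equation.

We work at a root of unity, where the ratios $T_k/\phi$ have an integer period $N$. We call (\ref{TQ}) \emph{maximal} if it has $n$ independent solutions which all acquire the same constant factor under $u\to u+N$. Maximal equations appear in two problems, which we shall solve together.

\subsection{The number of solutions of Baxter's equation}

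Krichever, Lipan, Wiegmann and Zabrodin \cite{KLWZ} expressed the fusion hierarchy, in any rank and with elliptic coefficients, through $n$ solutions of (\ref{TQ}) and their Wronskian. For the six-vertex model the two solutions carry the Bethe roots on either side of the equator \cite{PS}.

At roots of unity the second solution can be missing. Korff \cite{K} found that, for a chain of odd length and a root of odd order, it exists only for a small family of non-degenerate states. For $N=3$ there is a single such state of spin $1/2$, the one studied by Stroganov \cite{St}. For $N=5,7$ Korff counted them numerically up to $M=9$. He concluded by asking what the existence of a second solution means physically.

\subsection{Completeness for the restricted models}

The restricted solid-on-solid (RSOS) models were introduced in \cite{ABF} for $n=2$ and in \cite{JMO} for general $n$. They contain the Ising and hard hexagon models. Their fusion hierarchy terminates, as Baxter and Pearce first saw for hard hexagons \cite{BP}. Bazhanov and Reshetikhin \cite{BR89,BR90} used the termination to derive Bethe equations; see also \cite{JKMO,ZP}. In our language their argument says that every RSOS eigenvalue gives a maximal equation.

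This is only a necessary condition. To know the spectrum one must also show that every maximal equation comes from an eigenvector, and find the multiplicities. Eigenvectors of face models have been constructed by the algebraic Bethe ansatz \cite{FV}, and by separation of variables for antiperiodic chains with generic inhomogeneities \cite{FS}. Completeness is known for the six-vertex model with generic parameters \cite{TV} and for homogeneous rational chains \cite{MTVxxx,CLV}. For vertex models at roots of unity see \cite{MLP,HJM}, and for the XYZ chain see the recent preprint \cite{XYZ}. We know of no completeness theorem for the homogeneous restricted chains at general level, even for $n=2$ and trigonometric weights.

Two ideas in our proof come from elsewhere. The passage from generic to coinciding inhomogeneities by a freeness argument follows the strategy of Mukhin, Tarasov and Varchenko \cite{MTVsch}. The description of maximal equations by subbundles of a direct image is modelled on the theory of dormant opers in positive characteristic \cite{JP,Wa}, with an isogeny in place of the Frobenius map. The main new step is to prove that the maximal equations form a \emph{smooth connected} space. One simple eigenvalue, which the Perron--Frobenius theorem provides, then controls the whole spectrum.

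\subsection{Plan and main results}

\begin{description}
\item[Section 2.] We define the models and state the properties of their fusion matrices.
\item[Section 3.] We state the main result, Theorem \ref{main}: eigenvectors up to scale are in bijection with maximal equations.
\item[Section 4.] We identify maximal equations with vector bundles and prove smoothness and connectedness.
\item[Section 5.] We prove the main theorem.
\item[Section 6.] In the trigonometric case we answer Korff's question and obtain the numbers in his table as path counts. We also prove that a rational curve in a Grassmannian is real whenever its Wronskian at a root of unity has only non-negative zeroes.
\item[Section 7.] We summarize and say what is left open.
\end{description}

The fusion hierarchy is derived in the appendix. From the theory of the models we use only the Yang--Baxter and inversion relations.

\section{The restricted models and their fusion hierarchy}

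\subsection{Definition}

Fix integers $2\le n<N$ and a complex nome $|p|<1$. Put $q=e^{i\pi/N}$, $z=e^{2\pi iu/N}$ and
\[
[u]=\sin\frac{\pi u}{N}\prod_{k\ge1}(1-p^kz)(1-p^kz^{-1}).
\]
The zeroes of $[u]$ form the group $\Gamma=N\Z+N\tau\Z$ if $p=e^{2\pi i\tau}$, and $\Gamma=N\Z$ if $p=0$. For $0<k<N$ we take $\sqrt{[k]}$ holomorphic in $p$ and positive for real $p$.

A \emph{height} is a vector $a\in\Z^n$ with $a_1>\dots>a_n>a_1-N$. We write $a_{ij}=a_i-a_j$ and $|a|=a_1+\dots+a_n$, and set $a_{i+n}=a_i-N$. A \emph{path} is a sequence of heights with steps $a\to a+e_i$. Given its starting point, it is recorded as a word in the letters $i$. Let $\cP_m$ be the span of the paths with $m$ steps and $\cP_m(a,b)$ the part going from $a$ to $b$. The sign $\otimes$ between such spaces means concatenation.

The face operator acts on two-step paths starting at $a$ by
\begin{equation}
\begin{aligned}
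R(u)\,(ii)&=[1+u]\,(ii),\\
R(u)\,(ij)&=\frac{[1][a_{ij}-u]}{[a_{ij}]}\,(ij)+[u]\,\frac{\sqrt{[k+1]}\sqrt{[k-1]}}{[k]}\,(ji),\qquad k=|a_{ij}|,\ i\ne j .
\end{aligned}\label{R}
\end{equation}
A word which is not a path is read as zero. Let $R_j$ act on steps $j$ and $j+1$. Then \cite{JMO}
\begin{equation}
\begin{gathered}
R_1(u)R_2(u+v)R_1(v)=R_2(v)R_1(u+v)R_2(u),\\
R(u)R(-u)=[1+u][1-u],\qquad R(0)=[1].
\end{gathered}\label{YB}
\end{equation}

The weights are invariant under the maps
\[
\epsilon(a)=a+(1,\dots,1),\qquad \varrho(a)=(a_n+N,a_1,\dots,a_{n-1}).
\]
Heights modulo $\epsilon$ are the dominant $sl_n$ weights of level $N-n$, and $\varrho$ rotates the affine Dynkin diagram. Choose integers $r,d$ and set
\[
g=\epsilon^r\varrho^d,\qquad M=nr+Nd\ge1 .
\]
A path $\mathbf a=(a^0,\dots,a^M)$ is \emph{closed} if $a^M=ga^0$. The closed paths modulo $\epsilon$ form an orthonormal basis of the space of states $\cH$. For $d=0$ this is the periodic chain.

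Given inhomogeneities $\xi_1,\dots,\xi_M$, put $\phi(u)=\prod_j[u-\xi_j]$ and $\kappa=e^{i\pi(n-1)d/n}$. The transfer matrix is
\begin{equation}
T(u)\,\mathbf a=\kappa\sum_{\mathbf b}\ \prod_{j=1}^M\langle a^{j-1},b^{j-1},b^j|\,R(u-\xi_j)\,|a^{j-1},a^j,b^j\rangle\ \mathbf b , \label{T}
\end{equation}
where $\mathbf b$ runs over the closed paths for which every $a^j\to b^j$ is a step.

We call $\xi$ \emph{non-resonant} if $\xi_i-\xi_j\notin k+\Gamma$ for all $i,j$ and $0<k<N$. Equal inhomogeneities are allowed, so the homogeneous chain $\xi=0$ is non-resonant.

\subsection{The fusion matrices}

Let $\Theta_k$ be the space of entire functions $F$ for which $f=F/\phi$ satisfies
\begin{equation}
f(u+N)=f(u),\qquad f(u+N\tau)=q^{-2kr}f(u). \label{qp}
\end{equation}
For $p=0$ we ask instead that $f$ be rational in $z$ and finite at $0$ and $\infty$, with $f|_{z=0}=q^{-2kr}f|_{z=\infty}$. Let $D$ be the shift $(Df)(u)=f(u-1)$.

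Antisymmetric fusion of the auxiliary line gives operators $T_k(u)$ on $\cH$ with $T_1=T$. The appendix defines them and proves the following form of the known fusion hierarchy \cite{BR90,JKMO,ZP}.

\begin{proposition}\label{fusion}
The operators $T_k(u)$, $0\le k\le n$, commute for all $k$ and $u$. They are holomorphic in $(u,p,\xi)$ and have matrix elements in $\Theta_k$. Moreover $T_0=\phi(u)$ and $T_n=\phi(u+1)$. With $t_k=T_k/\phi$ one has
\begin{equation}
\Big(\sum_{m=0}^{N-n}h_m(u)D^m\Big)\Big(\sum_{k=0}^n(-1)^kt_k(u)D^k\Big)=1-c(u)D^N \label{closure}
\end{equation}
for meromorphic operators $h_m,c$ which commute with each other and with the $T_k$.
\end{proposition}

\subsection{Elementary properties}

We attach to the step $a\to a+e_i$ its \emph{content} $a_i$ and the \emph{cell} $(i,a_i)\in\Z^2/\Z(n,-N)$. Cells are partially ordered by the relations
\begin{equation}
(i,x)<(i,x+1),\qquad (i,x)<(i+1,x-1), \label{order}
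\end{equation}
both of which increase $x+iN/n$. The paths from $a$ to $b$ are the linear extensions of the set of cells with $a_i\le x<b_i$. Hence any two are connected by exchanges of adjacent letters which stay within the set of paths.

Consider a matrix element of $R(v)$ from a path with contents $(x,y)$ to one with contents $(x',y')$. By (\ref{R}) it is a constant multiple of
\begin{equation}
[v+m],\qquad m=y-x'=y'-x. \label{content}
\end{equation}
The ratio $[v+m]/[v]$ has period $N$ and is multiplied by $q^{-2m}$ under $v\to v+N\tau$.

By a \emph{rescaling} we mean a substitution $t_k\to\lambda^kt_k$ with $\lambda\in\C^\times$.

\begin{lemma}\label{elem}
Let $\xi$ be non-resonant.
\begin{enumerate}
\item[(a)] Each $T(\xi_j)$ is invertible. If $p$ is real and $\xi$ is imaginary, $T(\xi_j)/|\phi(\xi_j+1)|$ is unitary.
\item[(b)] The space $\cH$ is non-zero. If $p$ is real and $0<\xi_1-\xi_j<1$ for all $j>1$, then $T(\xi_1)$ has an algebraically simple eigenvalue.
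\item[(c)] Up to simultaneous conjugation and rescaling, the operators $t_k$ depend only on $p$ and the divisor $Z=\sum_j(\xi_j)$ on $\C/\Gamma$. A rescaling with $\lambda^n=1$ is a conjugation.
\item[(d)] Suppose that entries of $\xi$ which are congruent modulo $\Gamma$ are equal and adjacent. Near this point the $t_k$ are simultaneously conjugate to matrices depending holomorphically on $(p,Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At $u=\xi_j$ the $j$th face in (\ref{T}) is $[1]$ times the identity. So $T(\xi_j)$ is $\kappa[1]$ times a product of permutation matrices and the $M-1$ operators $R(\xi_j-\xi_i)$. These are invertible by (\ref{YB}). For real $p$ and imaginary $v$ we have $R(v)^*=R(-v)$, so $R(v)/|[1+v]|$ is unitary.

(b) Continue a closed path by $a^{j+M}=ga^j$. It then lists each cell once. Thus closed paths are the order preserving bijections $\sigma$ from the cells to $\Z$ with $\sigma\circ g=\sigma+M$. The map $g$ has $M$ orbits on the cells and raises $x+iN/n$ by $M/n$. Ordering the cells by $x+iN/n$, with ties broken $g$-invariantly, gives one such bijection.

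If two bijections do not differ by a constant, some pair of cells is consecutive in the first and reversed in the second. These two cells are incomparable. Exchanging them, together with their $g$-translates, lowers the finite number of $g$-orbits of reversed pairs. So any two closed paths are connected by exchanges and cyclic shifts.

The weights (\ref{R}) are positive for $0<u<1$. The graph of the non-negative matrix $\kappa^{-1}T(\xi_1)$ therefore contains the cyclic shift, which has finite order on $\cH$, and the shift combined with an exchange. It is strongly connected, and the Perron--Frobenius theorem applies.

(c) By (\ref{YB}), interchanging $\xi_j$ and $\xi_{j+1}$ conjugates the $t_k$ by an invertible face operator. Shifting $\xi_j$ by $N$ changes nothing. Let $x_j(\mathbf a)$ be the content of the $j$th step of $\mathbf a$. By (\ref{content}), shifting $\xi_j$ by $N\tau$ multiplies the coefficient of $\mathbf b$ in $t_k\mathbf a$ by $q^{2x_j(\mathbf b)-2x_j(\mathbf a)}$. Since $|b^0|=|a^0|+k$, this is a rescaling combined with conjugation by the $\epsilon$-invariant diagonal matrix $q^{2x_j(\mathbf a)-2|a^0|/n}$. For $\lambda^n=1$, conjugate by $\lambda^{|a^0|}$.

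(d) The stabilizer of the given point in the symmetric group is generated by adjacent transpositions $s_j$. By (\ref{YB}) it acts on germs of $\cH$-valued functions through
\[
(s_jf)(\xi)=\frac{R_j(\xi_j-\xi_{j+1})}{[1+\xi_j-\xi_{j+1}]}\,f(s_j\xi),
\]
and this action commutes with the $t_k$. It does not change the value of $f$ at the given point. Averaging a constant basis therefore gives an invariant holomorphic frame. In this frame the matrices of the $t_k$ are symmetric under the stabilizer, so they are holomorphic functions of $(p,Z)$.
\end{proof}

\section{Maximal equations and the spectrum}

We use the same letters for operators and their eigenvalues. A \emph{Baxter equation} is an equation (\ref{TQ}) with scalar coefficients $T_k\in\Theta_k$. It is \emph{maximal} if there are a constant $c\ne0$ and meromorphic solutions $Q_1,\dots,Q_n$ with
\[
Q_i(u)=c\,Q_i(u-N),\qquad \det\big(Q_i(u-j)\big)_{i,j=1}^n\not\equiv0 .
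\]
For non-resonant $\xi$ we shall see that the $Q_i$ can then be chosen entire, with
\begin{equation}
\det\big(Q_i(u-j)\big)_{i,j=1}^n=\phi(u). \label{wronski}
\end{equation}
Section 4 also defines the multiplicity of a maximal equation.

\begin{theorem}\label{main}
Let $2\le n<N$, $|p|<1$ and $M=nr+Nd\ge1$, and let $\xi$ be non-resonant.
\begin{enumerate}
\item[(i)] The functions $T_1,\dots,T_{n-1}$ form a joint eigenvalue of the RSOS transfer matrices on $\cH$ if and only if they are the coefficients of a maximal Baxter equation.
\item[(ii)] Every joint eigenspace is one-dimensional. The dimension of the generalized eigenspace equals the multiplicity of the equation.
\item[(iii)] Let $p$ be real and $\xi$ imaginary, for example $\xi=0$. Then the transfer matrices have an orthonormal eigenbasis and simple joint spectrum. There are exactly $\dim\cH$ maximal equations. Each has multiplicity one and satisfies
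\begin{equation}
\overline{T_k(-\bar u-1)}=(-1)^M\,T_{n-k}(u). \label{real}
\end{equation}
\end{enumerate}
\end{theorem}

For $n=2$ the theorem concerns the single family $T(u)$ of Andrews, Baxter and Forrester. The number $\dim\cH$ is a Verlinde number. The free fermion description of the paths (see \cite{KS}) gives
\[
\dim\cH=\frac nN\sum_{\{x_1,\dots,x_n\}}\frac{(x_1+\dots+x_n)^M}{(x_1\cdots x_n)^r},
\]
summed over the $n$-element sets of roots of $x^N=(-1)^{n-1}$. We shall not need this formula.

\section{The space of maximal equations}

\subsection{Definition}

The curves $E_p=\C^\times/p^{\Z}$ extend to a flat projective family over the disc $|p|<1$, the Tate curve. Its fibre $E_0$ is the projective line with $0$ and $\infty$ identified. The group $\Z_N$ acts by $z\to q^2z$. On every fibre the dualizing sheaf is trivialized by the invariant form $dz/z$.

Let $B$ be the space of pairs $(p,Z)$, where $Z$ is a non-resonant effective divisor of degree $M$ on the smooth part of $E_p$. It is a manifold of dimension $M+1$.

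Let $\cL=\cO(r\cdot o)$, where $o$ is the point $z=1$, and let $D^j\cL$ be its pull-back under $u\to u-j$. We regard sections of $\cL$ as functions of $z$ by multiplying them with $(z^{1/2}[u])^r$. For $p\neq0$ they then obey $Q(pz)=(-z)^{-r}Q(z)$. Condition (\ref{qp}), including its version for $p=0$, says that
\[
\phi^{-1}\Theta_k=\Hom\big(D^k\cL,\cL(Z)\big).
\]
These spaces have dimension $M$ and form a vector bundle over $B$.

Put $\cE=\bigoplus_{j\in\Z_N}D^j\cL$, with $\Z_N$ permuting the summands. An invariant local section of $\cE$ has components $y_j=Q(u-j)$ for a section $Q$ of $\cL$. Given $t_k\in\phi^{-1}\Theta_k$ with $t_0=1$, we obtain an equivariant bundle map
\begin{equation}
\cE\to\bigoplus_{j\in\Z_N}D^j\big(\cL(Z)\big),\qquad (y_j)\mapsto\Big(\sum_{k=0}^n(-1)^k\,t_k(u-j)\,y_{j+k}\Big)_j . \label{cyc}
\end{equation}
In local frames this is a cyclic band matrix of size $N$, with diagonal entries $\phi(u-j)$ up to units. By non-resonance at most one diagonal entry vanishes at any point. Hence $N-n$ suitable consecutive rows contain an invertible triangular minor, and the rank is everywhere at least $N-n$.

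Let $X$ be the reduced analytic space of all $(p,Z,t_1,\dots,t_n)$ such that (\ref{cyc}) has rank $N-n$ everywhere and
\begin{equation}
t_n=\gamma\,\frac{\phi(u+1)}{\phi(u)},\qquad \gamma^N=(-1)^M. \label{gamma}
\end{equation}
Given a lift $\xi$ of $Z$, a point of $X$ can be rescaled so that $\gamma=1$. We call the resulting Baxter equations its \emph{normalized forms}. They differ by rescalings with $\lambda^n=1$, and the rescaling factor is locally constant on $X$.

Every maximal equation is a normalized form of a point of $X$. Indeed, multiplying its solutions by a common exponential makes them $N$-periodic and rescales the coefficients. The periodic solutions give $n$ generically independent vectors in the kernel of (\ref{cyc}). Their Wronskian $w$ is $N$-periodic and obeys
\begin{equation}
w(u+1)=t_n(u)\,w(u), \label{abel}
\end{equation}
which gives (\ref{gamma}). The \emph{multiplicity} of the equation is the length of the fibre of $X\to B$ at this point.

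\subsection{Equations and subbundles}

Let $Y$ be the space of pairs $(p,W)$, where $W\subset\cE$ is a $\Z_N$-invariant subbundle on $E_p$ of rank $n$ and degree $-Nd$. It is open in the fixed locus of a relative Quot space; see \cite[Section 2.2]{HL}, and \cite{Po} for the analytic setting.

The \emph{Wronskian} of $W$ is the determinant of its projection to the coordinates $y_1,\dots,y_n$. This is a section of a line bundle of degree $nr+Nd=M$. Let $Y^\circ\subset Y$ be the Zariski open subset on which the divisor of the Wronskian belongs to $B$.

\begin{lemma}\label{iso}
Taking the kernel of (\ref{cyc}) is an isomorphism from $X$ to the reduced space of $Y^\circ$. Every normalized form of a point of $X$ is maximal and has entire solutions satisfying (\ref{wronski}).
\end{lemma}

\begin{proof}
The rank of (\ref{cyc}) is constant, so the kernels form a holomorphic family of invariant subbundles $W$ of rank $n$. Suppose none of $u,u+1,\dots,u+N-n-1$ lies in $Z$. Then the equations determine all coordinates of a vector of $W$ from $y_1,\dots,y_n$, so the Wronskian does not vanish at $u$. This applies at the node and at some point of every other $\Z_N$-orbit. By (\ref{gamma}) and (\ref{abel}), the divisor of the Wronskian is exactly $Z$. In particular $\deg W=nr-M=-Nd$.

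Conversely, let $W\in Y^\circ$ have Wronskian divisor $Z$. Cramer's rule expresses $y_0$ on $W$ through $y_1,\dots,y_n$, with coefficients $t_k\in\phi^{-1}\Theta_k$ which depend holomorphically on $W$. By (\ref{abel}), $t_n$ has the divisor of $\phi(u+1)/\phi(u)$. It also has the same multipliers, so it is a constant multiple of this function. The identity $\prod_{j\in\Z_N}t_n(u-j)=1$ gives (\ref{gamma}). By invariance $W$ lies in the kernel of (\ref{cyc}), and the rank bound forces equality. The two constructions are mutually inverse.

Finally, $W$ descends to a bundle on the punctured $z^N$-plane, where it is trivial. A frame gives $n$ entire $N$-periodic solutions. After multiplication by an exponential they solve the normalized equation. Their Wronskian is then $\phi$ times an entire function of period $1$ without zeroes, by which we divide $Q_1$.
\end{proof}

For $p=0$ the frame can be chosen algebraic. The $Q_i$ are then Laurent polynomials in $z$ times a common exponential.

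\paragraph{Bethe roots.}
Choose a flag of invariant subbundles $W_1\subset\dots\subset W_n=W$ and a frame adapted to it. Let $\mathsf Q_k=\det(Q_i(u-j))_{i,j\le k}$, so that $\mathsf Q_0=1$ and $\mathsf Q_n=\phi$. Up to an exponential and a non-vanishing factor of period $1$, $\mathsf Q_k$ is a product of finitely many factors $[u-u_j^{(k)}]$. Factorizing (\ref{TQ}) into first order operators gives
\[
T(u)=\phi(u)\sum_{k=1}^n\frac{\mathsf Q_k(u+1)\,\mathsf Q_{k-1}(u-1)}{\mathsf Q_k(u)\,\mathsf Q_{k-1}(u)},
\]
the nested Bethe form of \cite{BR90}. One bundle $W$ has infinitely many flags. This is why we count equations rather than sets of Bethe roots.

\subsection{Smoothness and connectedness}

\begin{proposition}\label{smooth}
The space $X$ is a connected complex manifold of dimension $M+1$.
\end{proposition}

\begin{proof}
\emph{Endomorphisms.} An invariant endomorphism of $\cE$ on $E_p$ is an operator $\sum_{k\in\Z_N}f_kD^k$ with $f_k\in\Hom(D^k\cL,\cL)$. Such an $f_k$ is constant, and it vanishes unless $q^{2kr}=1$. So the invariant endomorphisms form a subalgebra of $\C[\Z_N]$. This algebra is commutative and has no non-zero nilpotent elements. The argument includes the case $p=0$.

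\emph{Smoothness.} The obstruction to an infinitesimal extension of $W$ along the family is an invariant class in $H^1(E_p,W^*\otimes\cE/W)$. By Serre duality, the invariant part of this group is dual to the space of invariant maps $\cE/W\to W$. Such a map defines an invariant endomorphism of $\cE$ with square zero, and so it vanishes.

Hence $W$ extends. The extensions form an affine space, and averaging over $\Z_N$ gives an invariant one. Thus $Y$ is smooth over the disc. In particular it is reduced, and $X\cong Y^\circ$.

For $p\ne0$ the group acts freely. Let $\pi:E_p\to E'=E_p/\Z_N$ be the quotient map and put $\cF=\pi_*\cL$, so that $\cE=\pi^*\cF$. The bundle $\cF$ has rank $N$ and degree $r$. The fibre $Y_p$ parametrizes the subbundles $W'\subset\cF$ of rank $n$ and degree $-d$. By Riemann--Roch,
\[
\dim Y_p=\deg\big(W'^*\otimes\cF/W'\big)=nr+Nd=M .
\]
Points with $p\neq0$ are dense in $Y$, so $Y$ has pure dimension $M+1$.

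\emph{Connectedness of $Y_p$ for $p\ne0$.} Let $U\subset Y_p$ be the open set where $H^1(E',W'^*\otimes\cF)=0$. By duality this condition means $\Hom(\cF,W')=0$.

Outside $U$, the subbundle $W'$ contains the image of a non-zero endomorphism of $\cF$. By the first step this is the image $\cF_1$ of one of finitely many idempotents. Write $\cF=\cF_1\oplus\cF_2$, so that $W'=\cF_1\oplus W''$ with $W''\subset\cF_2$. The bundle $\cF$ is semistable, because $\pi^*\cF$ is a sum of line bundles of equal degree. Both summands therefore have slope $r/N$. The smoothness argument applies to $\cF_2$ as well, and shows that the possible $W''$ form a family of dimension
\[
\rk\cF_2\,\Big(\frac rN\rk W''-\deg W''\Big)=\frac{\rk\cF_2}{N}\,M<M .
\]
So $U$ is dense in $Y_p$.

Now take two points of $U$. Their underlying bundles have the same rank and degree, so they belong to one family over an irreducible base. (Both are extensions of a line bundle by $n-1$ copies of a fixed, sufficiently negative line bundle.) Restrict the base to the open set where $H^1(W'^*\otimes\cF)=0$. There the spaces $\Hom(W',\cF)$ form a vector bundle. The maps which are injective on every fibre form a Zariski open subset of its total space. This subset is irreducible, and it maps to $U$ with both points in the image. Hence $U$ and $Y_p$ are connected.

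\emph{Connectedness of $X$.} Since $Y_p$ is smooth and connected, its Zariski open subset $Y_p^\circ$ is connected for $p\ne0$. It is non-empty by Lemma \ref{elem}(b) and Lemma \ref{necessary} below, whose proof does not use the present proposition. So $X$ maps submersively onto the disc, with connected fibres over the punctured disc. The part $p\neq0$ of $X$ is therefore connected, and it is dense.
\end{proof}

\section{Proof of the main theorem}

We begin with the direction that goes back to Bazhanov and Reshetikhin.

\begin{lemma}\label{necessary}
For non-resonant $\xi$, every joint eigenvalue of the $T_k$ is a normalized form of a point of $X$. Its multiplier satisfies $c^n=(-1)^M$.
\end{lemma}

\begin{proof}
Evaluate (\ref{closure}) on a common eigenvector of all the operators in it, and put $\cD=\sum_k(-1)^kt_kD^k$. For generic $u_0$, the solutions of $\cD Q=0$ on $u_0+\Z$ form a space of dimension $n$. Each satisfies $Q=c\,D^NQ$, so $c\not\equiv0$.

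Since $D^N$ commutes with $\cD$, multiplication by $c$ preserves the solution space. An operator of order $n$ with constant term $1$ is determined by its solutions, whence $c\,\cD\,c^{-1}=\cD$. Lemma \ref{elem}(a) gives $t_1\not\equiv0$, and therefore $c(u)=c(u-1)$. Taking Wronskians and using (\ref{abel}), we find $c^n=\phi(u)/\phi(u-N)=(-1)^M$.

So $c$ is constant. After a rescaling all solutions on $u_0+\Z$ have period $N$. Then (\ref{cyc}) has rank $N-n$ generically, hence everywhere, and (\ref{gamma}) holds.
\end{proof}

By Lemma \ref{elem}(c) it makes sense to ask whether a point $x\in X$ is an eigenvalue, and with what multiplicity. The answers do not depend on the lift $\xi$ or on the normalized form. Since $c$ takes only finitely many values, nearby eigenvalues are brought into $X$ by the same rescaling.

\paragraph{Every maximal equation is an eigenvalue.}
By Lemma \ref{elem}(d), the points of $X$ which are eigenvalues form a closed analytic subset. Choose $0<p<1$ and distinct $\xi_j$ as in Lemma \ref{elem}(b). The simple eigenvalue of $T(\xi_1)$ persists for nearby parameters. Its eigenvector is a joint eigenvector and depends holomorphically on them.

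Lemma \ref{necessary} now gives a local section of $X\to B$ which consists of eigenvalues. Both spaces are manifolds of dimension $M+1$, so the image of this section is open. As $X$ is connected, every point of $X$ is an eigenvalue. Together with Lemmas \ref{iso} and \ref{necessary} this proves (i).

\paragraph{The generic spectrum is simple.}
Let $X'\subset X$ be the set where the points of $Z$ are distinct. It is the complement of a proper analytic subset, so it is connected. For $x\in X'$ let $m(x)$ be the dimension of the joint generalized eigenspace of $T(\xi_1),\dots,T(\xi_M)$ at the values prescribed by $x$.

The set $\{m\ge2\}$ is analytic and misses the open set just constructed. It therefore has dimension at most $M$, and its image in $B$ has measure zero. Thus
\begin{equation}
T(\xi_1),\dots,T(\xi_M)\ \text{ have simple joint spectrum} \label{generic}
\end{equation}
for some $(p,\xi)$. Failure of (\ref{generic}) is an analytic condition, so (\ref{generic}) holds outside a proper analytic subset of $\{|p|<1\}\times\C^M$.

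\paragraph{Specialization.}
Fix a point of $B$. Let $S$ be its local ring, which is regular of dimension $M+1$, and let $\mathfrak m$ be the maximal ideal of $S$. Expand the operators $t_k$ in local frames of the bundles $\phi^{-1}\Theta_k$. By Lemma \ref{elem}(d) the coefficients are commuting endomorphisms of the free module $\cV=\cH\otimes S$.

Spectral projections split $\cV$ into free $S$-modules $\cV_x$, one for each joint eigenvalue $x$ at the given point. The quotient $\cV_x/\mathfrak m\cV_x$ is the generalized eigenspace. By the holomorphic functional calculus, germs at $x$ of functions of $(p,Z,t_1,\dots,t_n)$ act on $\cV_x$. For generic parameters the operators are diagonalizable by (\ref{generic}), and their eigenvalues lie in $X$. A germ which vanishes on $X$ therefore acts by zero generically, hence identically. So $\cV_x$ is a finite module over $\cO_{X,x}$.

This ring is regular of dimension $M+1$ by Proposition \ref{smooth}. Local coordinates on $B$ form a regular sequence of length $M+1$ on $\cV_x$. By the Auslander--Buchsbaum formula \cite[Chapter 19]{E}, $\cV_x$ is free over $\cO_{X,x}$. A rank greater than one would make all nearby eigenvalues multiple, contrary to (\ref{generic}). Hence
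\begin{equation}
\cV_x/\mathfrak m\cV_x\ \cong\ \cO_{X,x}/\mathfrak m\,\cO_{X,x}. \label{fibre}
\end{equation}
The dimension of the right-hand side is the multiplicity of the equation. This algebra is a finite-dimensional complete intersection, so its socle is one-dimensional \cite[Chapter 21]{E}. The socle is the joint eigenspace. This proves (ii).

\paragraph{Real parameters.}
The locus of real $p$ and imaginary $\xi$ is a real form of the parameter space, so (\ref{generic}) holds on a dense subset of it. On this subset, Lemma \ref{elem}(a) shows that the eigenlines of the $T(\xi_j)$ are orthogonal. Every $T_k(u)$ preserves these lines and is therefore normal. Normality extends to the whole locus by continuity. Commuting normal operators have a common orthonormal eigenbasis. By (ii) the joint spectrum is simple, and all multiplicities are one.

It remains to prove (\ref{real}). Given a maximal equation, put
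\[
T_k^\#(u)=(-1)^M\,\overline{T_{n-k}(-\bar u-1)} .
\]
Since $\overline{\phi(-\bar u)}=(-1)^M\phi(u)$, this is again a Baxter equation. It is maximal, with solutions $\overline{Q_i(-\bar u-n-1)}$, so it is an eigenvalue by (i).

Let $Q=(Q_1,\dots,Q_n)$ satisfy (\ref{wronski}). The vectors $Q(\xi_j-1),\dots,Q(\xi_j-n)$ have rank $n-1$, because $\phi(\xi_j)=0$ and $\phi(\xi_j+1)\ne0$. Equation (\ref{TQ}) at $u=\xi_j$ and at $u=\xi_j-1$ gives two linear relations between them. These must be proportional, so
\[
T_1(\xi_j)\,T_{n-1}(\x_j-1)=\phi(\xi_j+1)\,\phi(\xi_j-1).
\]
With Lemma \ref{elem}(a) this yields
\[
T_1^\#(\xi_j)=\frac{|\phi(\xi_j+1)|^2}{\overline{T_1(\xi_j)}}=T_1(\xi_j).
\]
Where (\ref{generic}) holds, the two eigenvalues must coincide. Thus $T_k(-\bar u-1)^*=(-1)^MT_{n-k}(u)$ as operators on a dense subset of the real locus, and then on all of it. This proves (iii). \qed

\section{The trigonometric case}

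\subsection{Rational curves in Grassmannians}

Let $p=0$. The rational solutions of an equation in $X$ form an $n$-dimensional subspace of $\C(z)$ over the field $\C(z^N)$. Such a subspace is a rational curve in the Grassmannian $\mathrm{Gr}(n,N)$, parametrized by $z^N$.

Choose a $\C[z^N]$-basis $Q_1,\dots,Q_n$ of the polynomials in the subspace. Taking exterior products over $\C[z^N]$, expand
\[
Q_1\wedge\dots\wedge Q_n=\sum_{\text{heights }a}P_a\;z^{a_1}\wedge\dots\wedge z^{a_n}.
\]
The $P_a$ are the Pl\"ucker coordinates of the curve. The heights with $P_a\neq0$ have a least element $\alpha$, with entries in $[0,N)$, and a greatest element $\beta$. Modulo $N$, their entries are the exponents of the solutions at $0$ and at $\infty$.

The Wronskian is linear in the $P_a$, and its extreme terms have degrees $|\alpha|$ and $|\beta|$. It vanishes identically only if the $Q_i$ are dependent over $\C(z^N)$. On any projective variety of decomposable vectors $(P_a)$ it is therefore a linear projection without base points, hence a finite map. A curve whose Wronskian divisor is $Z$ gives a point of $X$ exactly when $\beta=g\alpha$. This is condition (\ref{qp}) for $p=0$.

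We use the following known result \cite{RRW,SS}. The curves with given $\alpha,\beta$ lie in a skew quantum Schubert variety of dimension $|\beta|-|\alpha|$, whose degree is the number of paths from $\alpha$ to $\beta$.

\begin{corollary}\label{count}
Let $p=0$ and let $\xi$ be imaginary. The number of points of $X$ over $Z$ with exponents $\alpha$ at $z=0$ equals the number of paths from $\alpha$ to $g\alpha$.
\end{corollary}

\begin{proof}
The degree formula gives an upper bound. These bounds add up to the number of closed paths modulo $\varrho$. The cyclic shift shows that the number of closed paths with a given value of $|a^0|$ does not depend on that value. So the sum is $(N/n)\dim\cH$.

Rescalings act freely, because $t_1\not\equiv0$. Each maximal equation thus comes from $N$ points of $X$, and each point has $n$ normalized forms. By Theorem \ref{main}(iii) the fibre has exactly $(N/n)\dim\cH$ points. Every bound is attained.
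\end{proof}

\begin{corollary}\label{shapiro}
Let $q=e^{i\pi/N}$ and $f_1,\dots,f_n\in\C[z]$. Suppose that
\[
\Wr(z)=\det\big(f_i(q^{\,n+1-2j}z)\big)_{i,j=1}^n
\]
is not identically zero and has only real non-negative zeroes. Then the span of $f_1,\dots,f_n$ over $\C(z^N)$ has a basis of real polynomials.
\end{corollary}

\begin{proof}
Replace the $f_i$ by a $\C[z^N]$-basis of all polynomials in their span. The new Wronskian divides the old one. Let $d$ be the degree of the curve. The curves of degree $d$ form a manifold of dimension $M=n(N-n)+Nd$. The polynomial $z^{-n(n-1)/2}\Wr(z)$ has degree at most $M$, and it maps this manifold to $\mathbb P^M$ with finite fibres. Such a map is open. Our curve is therefore a limit of curves for which this polynomial has $M$ positive zeroes, and it suffices to treat those.

For them $\alpha=(n-1,\dots,0)$ and $\beta=\epsilon^{N-n}\varrho^d\alpha$. So the functions $Q_i(z)=f_i(q^{n+1}z)$ define a point of $X$ with $r=N-n$ and imaginary $\xi$. The rescaling to a normalized form has modulus one. By (\ref{real}), the space of rational solutions is preserved by $Q(u)\mapsto\overline{Q(-\bar u-n-1)}$. In terms of the $f_i$ this map is $f(z)\mapsto\overline{f(\bar z)}$.
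\end{proof}

With the ordinary Wronskian and spans over $\C$, the corresponding statement is the conjecture of B. and M. Shapiro, proved in \cite{MTVsh}. A version for additive shifts is in \cite{MTVdisc}. For curves of positive degree, Sottile \cite{So} showed that enumerative problems of this type can have only real solutions, by placing the conditions far apart. Corollary \ref{shapiro} holds for every position of the zeroes on the half-line.

\subsection{The second solution of the six-vertex equation}

In the conventions of \cite{K} the six-vertex $TQ$-equation reads
\begin{equation}
\mathsf T(z)\,Q(z)=(z-1)^M\,Q(z\mathsf q^2)+(z\mathsf q^2-1)^M\,Q(z\mathsf q^{-2}). \label{six}
\end{equation}
In the sector of spin $S^z$, the ratio $\mathsf T(z)/(z-1)^M$ has the limits
\begin{equation}
\mathsf q^{S^z}+\mathsf q^{-S^z}\ \text{ at } z=0,\qquad \mathsf q^M\big(\mathsf q^{S^z}+\mathsf q^{-S^z}\big)\ \text{ at } z=\infty. \label{limits}
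\end{equation}

Let $M$ and $N$ be odd and let $\mathsf q$ be a primitive $N$th root of unity. After a Galois conjugation we may take $\mathsf q=-q$. The substitution $\mathsf T=q^{M/2}(z-1)^Mt_1$, together with a shift and an exponential factor in $Q$, turns (\ref{six}) into (\ref{TQ}) with
\[
n=2,\qquad p=0,\qquad \xi=0,\qquad r=\tfrac12(M-N),\qquad d=1 .
\]
Condition (\ref{qp}) follows from (\ref{limits}), since $\mathsf q^M=q^{2r}$. The solutions on the two sides of the equator have the form $\mathsf q^{\pm S^zu}\mathcal Q^\pm(z)$ with polynomials $\mathcal Q^\pm$. Their multipliers agree because $\mathsf q^{2NS^z}=1$.

Theorem \ref{main} now answers Korff's question in this case. \emph{A six-vertex eigenvalue admits two independent solutions with a common multiplier if and only if it is also an eigenvalue of the critical Andrews--Baxter--Forrester model.} Here the model has heights $h=a_{12}\in\{1,\dots,N-1\}$ and boundary condition $h_M=N-h_0$.

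For $S^z=1/2$ the two exponents at $z=0$ differ by $\pm(N-1)/2$ modulo $N$. By Corollary \ref{count}, the number of polynomials $\mathsf T$ with the limits (\ref{limits}) and two such solutions is the number of $M$-step walks on $\{1,\dots,N-1\}$ from $(N-1)/2$ to $(N+1)/2$.

\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
$M$ & 3 & 5 & 7 & 9\\ \hline\hline
$N=3$ & 1 & 1 & 1 & 1\\ \hline
$N=5$ & 3 & 8 & 21 & 55\\ \hline
$N=7$ & 3 & 10 & 33 & 108\\ \hline
\end{tabular}

\smallskip
{\small \textbf{Table 1}. The number of maximal six-vertex equations with $S^z=1/2$.}
\end{center}

These are the twelve numbers found in \cite[Table 1]{K}. The row $N=3$ is Stroganov's solution. The count in \cite{K} also prescribes the degrees of $\mathcal Q^\pm$, which ours does not.

\section{Conclusions}

The results fall into two groups.

\begin{enumerate}
\item For the elliptic RSOS models of type $A^{(1)}_{n-1}$, the functional equations determine the spectrum exactly. Every maximal Baxter equation occurs, and each has one eigenvector. For the homogeneous chain with real nome the joint spectrum is simple, and the number of maximal equations is a Verlinde number.

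\item For trigonometric weights the same equations describe rational curves in Grassmannians. The theorem identifies the six-vertex eigenvalues with two solutions at odd roots of unity, and it shows that positive zeroes of the Wronskian force the curve to be real.
\end{enumerate}

We have not treated resonant inhomogeneities. They would be needed to reach models with fused representations on the sites, and with them Schubert conditions of higher codimension. The proof also gives no closed formula for the eigenvector attached to a bundle $W$.

\appendix

\section{Derivation of the fusion hierarchy}

We prove Proposition \ref{fusion}. The relations are those of \cite{BR90,JKMO,ZP}. We obtain them from a Koszul complex, which also fixes our normalizations.

\paragraph{A change of basis.}
Rescale each step $b-e_i\to b$ by the factor $\prod_{l\ne i}\sqrt{[\,|b_{il}|\,]}$. This rescaling is invariant under $\epsilon$ and $\varrho$. In the new basis, the coefficient of $(ji)$ in $R(u)(ij)$ is
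\begin{equation}
[u]\,\frac{[a_{ij}+1]}{[a_{ij}]}, \label{gauge}
\end{equation}
and the diagonal coefficients are unchanged. The space $A=\ker R(1)$ is spanned by the differences $(ij)-(ji)$, where as before a word which is not a path is zero. Let $A_l\subset\cP_m$ be the copy of $A$ on steps $l,l+1$. For $m<N$ put
\[
\Lambda^m=\bigcap_lA_l,\qquad S^m=\cP_m\Big/\sum_lA_l .
\]

The two relations (\ref{order}) are covering relations in every shape with fewer than $N$ cells. Indeed, the second is always a cover. The first fails to be one only for $N=n+1$, and then the interval it spans has $N$ cells. Two cells which form a cover are consecutive in some linear extension, and all linear extensions are connected by exchanges. This gives the following two descriptions.

\begin{itemize}
\item The coefficients of a vector in $\Lambda^k$ change sign under exchanges and vanish on words containing $ii$. So $\Lambda^k(a,b)=0$ unless $b=a+\sum_{i\in I}e_i$ for a $k$-element set $I$. In that case it is spanned by the alternating sum of all paths from $a$ to $b$. In particular $\Lambda^k=0$ for $n<k<N$.

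\item In $S^m(a,b)$ all paths are identified. They vanish exactly when the shape contains two cells $(i,x)$ and $(i+1,x-1)$. So, for $|b|-|a|=m$, this space is one-dimensional if
\begin{equation}
b_{i+1}<a_i\le b_i\quad\text{for all } i, \label{interlace}
\end{equation}
and zero otherwise. In particular $S^m=0$ for $N-n<m<N$.
\end{itemize}

\paragraph{The exact sequence.}
For $0<m<N$ the identity of $\cP_m$ induces a complex
\begin{equation}
0\to\Lambda^m\to\Lambda^{m-1}\otimes S^1\to\dots\to\Lambda^1\otimes S^{m-1}\to S^m\to0 . \label{koszul}
\end{equation}
We claim that it is exact. Fix the end points $a,b$. A basis of the complex is indexed by the intermediate heights $a'$ with
\[
a'_i\in\{a_i,a_i+1\},\qquad b_{i+1}<a'_i\le b_i .
\]
The inequalities already imply that $a'$ is a height, and they constrain each coordinate separately. So the index set is empty or a cube. The differential has a non-zero coefficient along every edge of the cube. If the cube has positive dimension, the complex is the cone of an isomorphism between two opposite faces, and it is exact.

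The cube is a single point only if $a_i\in\{b_i,b_{i+1}\}$ for every $i$. If $a_i=b_{i+1}$ for one index, then $a_{i+1}\neq b_{i+1}$, and the same equality follows for all indices. This gives $m=N$. Otherwise $m=0$. Both cases are excluded, which proves the claim.

\paragraph{The traces.}
Give $m$ auxiliary steps the parameters $u-m+1,\dots,u$. A site with inhomogeneity $0$ is carried through them by the operator
\begin{equation}
R_m(u)\cdots R_1(u-m+1):\ \cP_1\otimes\cP_m\to\cP_m\otimes\cP_1 . \label{site}
\end{equation}
By (\ref{YB}) it respects each $A_l$. So the monodromy along the chain acts on every term $V$ of (\ref{koszul}) and commutes with the differentials.

For closed paths $\mathbf a,\mathbf b$ the monodromy gives a map $V(a^M,b^M)\to V(a^0,b^0)$. Compose it with $g$, take the trace, and multiply by $\kappa^m$. This defines a transfer matrix for $V$. It is additive on exact sequences and multiplicative on tensor products.

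Denote the transfer matrices of $\Lambda^k$ and $S^m$ by $\mathsf E_k(u)$ and $\mathsf H_m(u)$. They all commute, because the product of face operators which interchanges two groups of auxiliary steps respects the $A_l$, commutes with $g$, and is generically invertible. Exactness of (\ref{koszul}) gives
\begin{equation}
\Big(\sum_{m=0}^{N-n}\mathsf H_m(u)D^m\Big)\Big(\sum_{k=0}^n(-1)^k\mathsf E_k(u)D^k\Big)=1+(-1)^n\,\mathsf H_{N-n}(u)\,\mathsf E_n(u-N+n)\,D^N . \label{EH}
\end{equation}

Suppose one of the first $k-1$ auxiliary parameters equals the inhomogeneity of a site. Then (\ref{site}) contains a factor $R_{l+1}(1)R_l(0)$, and it vanishes on $\cP_1\otimes\Lambda^k$. So $\mathsf E_k$ vanishes at $u=\xi_j+1,\dots,\xi_j+k-1$.

By (\ref{content}), each matrix element of
\[
t_k(u)=\frac{\mathsf E_k(u)}{\phi(u)\phi(u-1)\cdots\phi(u-k+1)}
\]
is a sum of products of ratios $[v+m]/[v]$. In each product the integers $m$ telescope along the chain. Their sum is the total content of the auxiliary path at the right end minus that at the left end, which is congruent to $kr$ modulo $N$. So $t_k$ satisfies (\ref{qp}).

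The zeroes found above now show that $T_k=\phi\,t_k$ is entire in $u$ for generic $\xi$. Its possible singular set in $(u,p,\xi)$ has codimension two, so it is holomorphic everywhere. The substitution $D\mapsto\phi(u)^{-1}D$ turns (\ref{EH}) into (\ref{closure}).

\paragraph{The quantum determinant.}
It remains to compute $T_n$. Let $\omega_a=\sum_w\sgn(w)\,w$ be the generator of $\Lambda^n(a,\epsilon a)$. The operator (\ref{site}) with $m=n$ sends $(i)\otimes\omega_{a+e_i}$ to $f(u)\,\omega_a\otimes(i)$ for a scalar function $f$. Here the integers in (\ref{content}) add up to $1$, and $f$ vanishes at $u=1,\dots,n-1$. An elliptic function with at most one simple pole is constant, so
\[
f(u)=\delta\,[u+1]\,[u-1]\cdots[u-n+1].
\]
The case $p=0$ follows by continuity.

To find $\delta$ put $u=0$, so that the last factor in (\ref{site}) is $[1]$. Let $s\ge0$ be maximal with $a_{i+s}=a_i-s$, and read letters modulo $n$. There is a path from $a$ to $\epsilon a$ of the form $(w,i,i+1,\dots,i+s)$, where $w$ lists the remaining letters.

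Only one term contributes to the coefficient of this path followed by $i$. It starts from the word $(i,w,i+1,\dots,i+s,i)$, which has relative sign $(-1)^s$. The first letter is exchanged with each letter of $w$, with the weights (\ref{gauge}) at $1-n,\dots,-s-1$. The next $s$ faces are diagonal and contribute $[s+1]\cdots[2]$. Since
\[
(-1)^s\,[2]\cdots[s+1]=\prod_{l=1}^s[-l]\,\frac{[l+1]}{[l]},
\]
we obtain
\[
\delta=\prod_{j\ne i}\frac{[a_{ij}+1]}{[a_{ij}]}=\frac{G(a+e_i)}{G(a)},\qquad G(a)=\prod_{j<l}[a_{jl}] .
\]
The function $G$ is invariant under $g$, so these factors cancel along a closed path. Finally $g\,\omega_a=(-1)^{(n-1)d}\omega_{ga}$, and this sign cancels against $\kappa^n$. As $\epsilon$ acts trivially on $\cH$, we conclude that $T_n=\phi(u+1)$. \qed

\end{document}
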